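\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[noend]{algorithmic}
\usepackage[section,boxed]{algorithm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\congest}{\textsf{CONGEST}}
\newcommand{\tO}{\widetilde O}
\newcommand{\hO}{\widehat O}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\one}{\mathbf 1}

\title{Distributed Exact Minimum $s$-$t$ Cut and Minimum Cost Flow\\ in Sublinear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the minimum $s$-$t$ cut, maximum flow and minimum cost flow problems in the \congest{} model, on directed graphs with polynomially bounded capacities and costs. For a network with $n$ nodes and diameter $D$, we give a randomized algorithm that solves all three problems \emph{exactly} in $(n^{3/4}+\sqrt{nD})\cdot n^{o(1)}$ rounds. This is sublinear whenever $D\le n^{1-\Omega(1)}$. The best published bound was $(n+\sqrt n D)\cdot n^{o(1)}$, due to de Vos [SIROCCO 2023]. As far as we know, no sublinear exact algorithm was available for general capacities, even for undirected minimum $s$-$t$ cut in sparse networks of logarithmic diameter.

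The previous bound is the product of $\sqrt n$ interior point iterations and the $\sqrt n+D$ rounds that one Laplacian system requires. We improve neither factor. Instead we design an interior point method whose variables run on different clocks: for a nested family of node sets, the potentials on a set of size $k$ are recomputed only $\sqrt k\cdot n^{o(1)}$ times. We combine it with a greedy tree packing that finds about $n/\ell$ nodes such that, once their potentials are fixed, a Laplacian system can be solved in about $\ell+n^{1/4}$ rounds.
\end{abstract}

\section{Introduction}

The minimum cut between two nodes of a network determines how much can be sent from one to the other. In the centralized setting it can be computed in almost-linear time, and so can a minimum cost flow \cite{CKLPPS}. We ask how fast a network can compute these objects by itself when its links have small bandwidth, that is, in the \congest{} model (Section~\ref{sec:prelim}). We write $n$ for the number of nodes, $m$ for the number of links and $D$ for the diameter.

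Das Sarma et al.\ \cite{DasSarma} showed that both the global minimum cut and the minimum $s$-$t$ cut need $\widetilde\Omega(\sqrt n+D)$ rounds, even approximately. For the \emph{global} cut this bound was matched in stages. Ghaffari and Kuhn \cite{GK} matched it with a $(2+\epsilon)$-approximation. Nanongkai and Su \cite{NS} did so with a $(1+\epsilon)$-approximation, and gave a sublinear exact algorithm for small cuts. Daga et al.\ \cite{DHNS} obtained a sublinear exact algorithm for simple graphs, and Dory et al.\ \cite{DEMN} reached $\tO(\sqrt n+D)$ for weighted graphs.

For the \emph{$s$-$t$} cut, a comparable bound is known only for $(1+\epsilon)$-approximation in undirected graphs \cite{GKKLP}. Sublinear exact algorithms cover special cases: sparse graphs with small capacities \cite{FGLPSY}, unweighted bipartite matching and vertex connectivity (see \cite{BJMY}), and restricted network families \cite{deVos}. For general instances the best published algorithm is that of de Vos \cite{deVos}. It runs the $\tO(\sqrt n)$ iterations of the Lee--Sidford interior point method \cite{LS}, solving Laplacian systems in each. A Laplacian system needs $\widetilde\Omega(\sqrt n+D)$ rounds \cite{FGLPSY}, so this approach cannot give a sublinear bound, however small $D$ is.

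\paragraph{Results.} We give a sublinear exact algorithm for the general problem.

\begin{theorem}\label{thm:main}
In the \congest{} model, a minimum cost flow, a maximum $s$-$t$ flow and a minimum $s$-$t$ cut of a directed graph with polynomially bounded integer capacities, costs and demands can be computed exactly, with high probability,\footnote{With high probability (w.h.p.) means with probability $1-n^{-C}$ for any desired constant $C$.} in $(n^{3/4}+\sqrt{nD})\cdot n^{o(1)}$ rounds.
\end{theorem}

The bound is $n^{3/4+o(1)}$ for all $D\le\sqrt n$. It is polynomially sublinear whenever $D$ is, which is the whole range allowed by the $\Omega(D)$ lower bound. It does not match $\widetilde\Omega(\sqrt n+D)$, and closing that gap remains open. Table~\ref{tab} compares the bounds.

\paragraph{Techniques.} Laplacian systems are slow to solve because of long, thin parts of the network, and few nodes suffice to break up such parts. Our first contribution (Section~\ref{sec:sep}) makes this precise. For every $\ell$ we find $\tO(n/\ell)$ nodes such that, with their potentials fixed, $q$ systems can be solved together in about $\ell+qn^{1/4}$ rounds. We do this by building low-congestion shortcuts \cite{GH} from a greedy tree packing. As in \cite{Thorup,NS}, each tree avoids the edges loaded by the earlier ones, but here the final loads are used as lengths for finding the separator. Removing a small set to allow short routes with low congestion is also the idea behind hop-constrained expander decompositions \cite{HRG}.

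Our second and main contribution (Section~\ref{sec:flow}) is an interior point method that can exploit these separators. It recomputes the potentials on a separator of size $n/\ell$ only about $\sqrt{n/\ell}$ times. Each time costs about $\ell$ rounds, for a total of $\sqrt{n\ell}$, and at $\ell=\sqrt n+D$ a global solve becomes affordable. The method rests on three ideas.

First, we add to the barrier weights the leverage scores of each separator's Schur complement, divided by the size of the separator. This forces the Schur complement onto a small set to change slowly. Second, the weights cannot be steered by a globally normalized step, since normalizing costs $D$ rounds. Each edge therefore corrects its own weight by a fixed piecewise linear rule. Third, the flow may violate conservation at a separator, and the violation is removed gradually. The correction changes the desired weights, which in turn creates new violations. An energy argument in the style of dissipative systems \cite{Willems} shows that this feedback loop is stable.

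Leverage score weights are due to Lee and Sidford \cite{LS}. Making them contractive by slightly lowering the exponent of the conductances follows \cite{LS,BLSS}, and tolerating coordinatewise errors follows \cite{CLS}. Nested separators have been used to speed up each iteration of a sequential interior point method \cite{DGGLPSY}. Here they reduce the number of iterations in which a variable takes part.

\begin{table}[t]
\centering
\begin{tabular}{|c|c|c|}
\hline
\textbf{Reference} & \textbf{Time} & \textbf{Guarantee}\\
\hline
Das Sarma et al.\ \cite{DasSarma} & $\widetilde\Omega(\sqrt n+D)$ & any approximation\\
Ghaffari et al.\ \cite{GKKLP} & $(\sqrt n+D)\,\epsilon^{-3}n^{o(1)}$ & $1+\epsilon$, undirected, no costs\\
\hline
Forster et al.\ \cite{FGLPSY} & $m^{3/7+o(1)}(\sqrt nD^{1/4}+D)$ & exact, unit capacities\\
de Vos \cite{deVos} & $(n+\sqrt nD)\,n^{o(1)}$ & exact\\
This paper & $(n^{3/4}+\sqrt{nD})\,n^{o(1)}$ & exact\\
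\hline
\end{tabular}
\caption{Flows and $s$-$t$ cuts in general networks.}\label{tab}
\end{table}

\section{Preliminaries}\label{sec:prelim}

\paragraph{Communication Model.} The network is a connected undirected graph $G=(V,E)$ whose nodes have distinct $O(\log n)$-bit IDs. In each synchronous round, $O(\log n)$ bits may cross each link in each direction. Local computation is free. Using a BFS tree, $k$ messages can be broadcast in $O(k+D)$ rounds. We may thus assume that all nodes know $n$ and, up to a factor of two, $D$. We assume that $n$ is sufficiently large.

\paragraph{Minimum Cost Flow Problem.} Each link carries $O(1)$ directed \emph{edges}, known to its endpoints. We also allow $O(1)$ edges between each node and a virtual \emph{ground} node $\bot$, which does not communicate. An edge $e$ has a capacity $\capa(e)\ge1$ and a cost $\cost(e)$, and each node of $V$ has a demand. All of these are integers of absolute value $n^{O(1)}$. A flow is feasible if it respects the capacities and the net inflow at each node of $V$ equals its demand. We assume that a feasible flow exists. Each node must learn the values, on its own edges, of a feasible flow of minimum cost.

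\paragraph{Notations.} $\tO$ hides polylogarithmic factors and $\hO$ hides $n^{o(1)}$ factors. Arithmetic on vectors is coordinatewise. For a positive vector $w$, let $\langle a,b\rangle_w=\sum_iw_ia_ib_i$, with norm $\|\cdot\|_w$. For a positive definite matrix $M$, let $\|y\|_M^2=y^\top My$. We write $M\approx_\epsilon M'$ if $e^{-\epsilon}M\preceq M'\preceq e^{\epsilon}M$. A \emph{grounded Laplacian} of a graph is a weighted Laplacian plus a positive diagonal matrix, with all edge weights and added entries between $n^{-O(1)}$ and $n^{O(1)}$. To \emph{solve} a linear system means to solve it with additive error $n^{-C}$, for any desired constant $C$.

\paragraph{Laplacian Solvers.} In \emph{$q$-congested part-wise aggregation} we are given connected node sets with IDs, called \emph{parts}, and each node lies in at most $q$ parts. A node holds an $O(\log n)$-bit value for each of its parts. It must learn an aggregate, such as the sum or the minimum, of the values in each of these parts.

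\begin{lemma}[{\cite[Theorem 1]{FGLPSY}, \cite[Section 4]{ALHZG}}]\label{lem:solver}
A system in a grounded Laplacian of $G$ can be solved w.h.p.\ in $\hO(\sqrt n+D)$ rounds. In any connected network with between $n^{1/10}$ and $n$ nodes, a system in a grounded Laplacian of that network can be solved w.h.p.\ using $n^{o(1)}$ rounds and $n^{o(1)}$ calls to $n^{o(1)}$-congested part-wise aggregation.
\end{lemma}

\begin{lemma}[{\cite[Theorem 3]{FGLPSY}}]\label{lem:schur}
Let $S$ be the Schur complement of a grounded Laplacian of $G$ onto $X\subseteq V$. In $\poly(1/\epsilon)\cdot\hO(\sqrt n+D+|X|)$ rounds, w.h.p.\ all nodes can learn the same matrix $\widetilde S\approx_\epsilon S$.
\end{lemma}

The cited results concern ordinary Laplacians, and the usual doubling gives the forms above. Take two copies of the graph, and join the copies of each node by an edge whose weight is half the added diagonal entry. On vectors $(y,-y)$, the resulting Laplacian and its Schur complement act as the grounded ones. For Lemma~\ref{lem:schur}, the cited theorem yields a graph with $\tO(|X|/\epsilon^2)$ edges that has approximately the same Schur complement, and we broadcast this graph.

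\section{Distributed Algorithm for Solving Systems behind a Separator}\label{sec:sep}

This section shows that linear systems become cheap once the values at a few nodes are fixed. These nodes depend only on the network, not on the systems.

\begin{theorem}\label{thm:sep}
For any integer $1\le\ell\le n$, in $\tO(n^{3/4}+\ell+D)$ rounds we can compute a set $Z$ of $\tO(n/\ell)$ nodes with the following property w.h.p. Let $X\supseteq Z$, and let $M$ be the principal submatrix on $V\setminus X$ of a grounded Laplacian of $G$. Then any $q\le n^{O(1)}$ systems in $M$ can be solved w.h.p.\ in $\hO(\ell+qn^{1/4})$ rounds, given $n^{o(1)}$ fresh shared random bits.
\end{theorem}

We use the clustering of Miller, Peng and Xu \cite{MPX}. Given positive integer link lengths and a parameter $r\ge1$, every node $u$ draws an exponential random shift of mean $r$. Every node $v$ then joins the node $u$ that minimizes $\operatorname{dist}(u,v)$ minus the shift of $u$. W.h.p.\ a delayed BFS computes the clusters in $O(r\log n)$ rounds, each with a rooted spanning tree of weighted depth $O(r\log n)$. A fixed ball of radius $d$ meets more than one cluster with probability at most $2d/r$. Let $d=\Theta(\ell\log n)$ be the resulting bound on the weighted diameter of a cluster when $r=\ell$.

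\paragraph{Step 1: Pack Forests Greedily.} Start with $y_e=1$ on every link. Repeat the following $T=\Theta(\lceil n^{3/4}/\ell\rceil\log n)$ times. In iteration $t$, cluster with lengths $\lceil y_e\rceil$ and $r=4d$, and let $\mathcal F_t$ be the forest of cluster trees. Let $\operatorname{size}_t(e)$ be the number of nodes below $e$ in $\mathcal F_t$, or $0$ if $e\notin\mathcal F_t$. Multiply each $y_e$ by $1+\operatorname{size}_t(e)/n$.

Call $v$ \emph{padded} in $\mathcal F_t$ if its ball of radius $d$, in the lengths used for $\mathcal F_t$, lies in one cluster. Nodes learn whether they are padded by a delayed BFS from the links between clusters. In each iteration a node is padded with probability at least $1/2$, whatever happened before. So w.h.p.\ every node is padded in at least $T/4$ forests. The step takes $\tO(T\ell)=\tO(n^{3/4}+\ell)$ rounds.

One iteration raises $\sum_ey_e$ by at most the average weighted depth of a node, which is $\tO(\ell)$. Also $\ln(1+a)\ge a/2$ for $a\in[0,1]$. Hence at the end
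\begin{equation}\label{eq:load}
\sum_e(y_e-1)=\tO(n),\qquad\text{and}\qquad \sum_{t}\operatorname{size}_t(e)\le2n\ln y_e=O(n\log n)\quad\text{for every }e.
\end{equation}

\paragraph{Step 2: Compute the Separator.} Cluster once more, with the final lengths and $r=\ell$. Let $Z$ be the set of nodes with a neighbor in another cluster. A node $v$ is in $Z$ with probability at most $2\max_{e\ni v}\lceil y_e\rceil/\ell$. By \eqref{eq:load}, the expected size of $Z$ is $\tO(n/\ell)$. We keep the smallest set from $O(\log n)$ trials.

Each component of $G-Z$ lies in one cluster. Its nodes are thus within distance $d$ of each other in the final lengths, and also in all earlier lengths. So if $v\notin Z$ is padded in $\mathcal F_t$, then the whole component of $v$ lies in one tree of $\mathcal F_t$.

\paragraph{Step 3: Aggregate in $G-Z$.} We solve $q$-congested part-wise aggregation with parts in $G-Z$ in $\tO(\ell+qn^{1/4})$ rounds. Messages may use all of $G$. Neighbors first exchange the IDs of their parts.

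In each part, every node becomes a \emph{port} independently with probability $\min\{1,\Theta(\log n)/\ell\}$. The ports grow BFS trees of depth $\ell$ inside the part and collect the values along them. W.h.p., either all nodes of the part are reached, or the part has no port and fewer than $\ell$ nodes. In the latter case it elects a leader by flooding the smallest of random priorities, and aggregates along a BFS tree. W.h.p.\ each node forwards $O(\log n)$ priorities.

A part with ports picks $O(\log n)$ random forests by hashing its ID. In each of them, the ports send their values toward the roots, deepest nodes first and combining values on the way. The results return along the same paths. W.h.p.\ every port is padded in one of the chosen forests. By Step 2 it receives the correct aggregate there, and passes it down its BFS tree.

Each part runs for $\tO(\ell)$ rounds and sends $\tO(1)$ messages over each link it uses. A link lies inside at most $q$ parts. By \eqref{eq:load}, the expected number of parts that use $e$ as a forest link is at most
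\[
O(\log n)\cdot\frac1T\sum_tq\cdot\operatorname{size}_t(e)\cdot\frac{O(\log n)}{\ell}=\tO\Big(\frac{qn}{T\ell}\Big)=\tO(qn^{1/4}).
\]
With a hash function of polylogarithmic independence, the same bound holds w.h.p. Starting the parts after random delays \cite{Ghaffari}, also obtained by hashing, completes all of them in $\tO(\ell+qn^{1/4})$ rounds. The hash functions need $\tO(1)$ shared random bits.

\paragraph{Step 4: Solve the Systems.} The matrix $M$ is a direct sum of grounded Laplacians, one for each component of $G-X$. A component with fewer than $n^{1/10}$ nodes gathers its systems at one node in $O(qn^{1/5})$ rounds. In all other components we run $q$ copies of the second solver of Lemma~\ref{lem:solver} side by side. One ordinary round of all copies takes $O(q)$ rounds. One aggregation call of all copies is an $\hO(q)$-congested instance in $G-Z$, to which Step 3 applies. This proves Theorem~\ref{thm:sep}.

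\section{Minimum Cost Flow Algorithm}\label{sec:flow}

Section~\ref{sec:weights} sets up the linear program and the weights. Section~\ref{sec:algo} presents the algorithm and proves that it is correct. Section~\ref{sec:impl} implements it in the network and counts the rounds.

\subsection{Harmonic Extensions and Multilevel Weights}\label{sec:weights}

\paragraph{The linear program.} After the preprocessing in Appendix~\ref{sec:init}, the optimal flow is unique, every link carries an edge, and every node has an edge to $\bot$. We remove the capacities in the standard way. An edge $e=(u,v)$ becomes a \emph{middle node} $m_e$ with demand $\capa(e)$ and two uncapacitated \emph{arcs}. The arc $(u,m_e)$ has cost $\cost(e)$ and carries the flow of $e$. The arc $(v,m_e)$ has cost $0$ and carries the unused capacity. The demand of $v$ decreases by $\capa(e)$.

Let $U$ consist of $V$ and the middle nodes, and let $N=O(n^2)$ be the number of arcs. Note that $N\ge|U|$. Let $A\in\mathbb R^{N\times U}$ be the incidence matrix, whose row for arc $i$ is $a_i=\one_{\rm head}-\one_{\rm tail}$. It has no column for $\bot$, and all vectors on $U$ are taken to be $0$ at $\bot$. The problem and its dual are
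\[
\min\{c^\top x: A^\top x=b,\ x\ge0\},\qquad \max\{b^\top\phi: s=c-A\phi\ge0\}.
\]

\paragraph{Levels.} Let $R=2^{\lceil\sqrt{\log n}\rceil}$, $n_j=R^{2j}$ and $\bar D=\max\{\sqrt n,D\}$. Let $j_0$ be the first index with $n_{j_0}\ge Rn/\bar D$, and let $J>j_0$ be the first with $n_J\ge n$. Let $\Lambda$ be the first index greater than $J$ with $n_\Lambda\ge N$. Thus $\Lambda=O(\sqrt{\log n})$. For $j_0\le j<J$, take $Z_j$ from Theorem~\ref{thm:sep}, with $\ell_j=\tO(n/n_j)$ chosen so that $|Z_j|\le n_j/2$. Note that $\ell_j\le\bar D$. Define
\[
X_j=\emptyset\ \ (j<j_0),\qquad X_j=Z_{j_0}\cup\dots\cup Z_j\ \ (j_0\le j<J),\qquad X_j=V\ \ (J\le j<\Lambda),\qquad X_\Lambda=U.
\]
These sets are nested, and $|X_j|\le n_j$.

\paragraph{Harmonic extensions.} Given positive arc conductances $\kappa$, let $K=\diag(\kappa)$ and $L=A^\top KA$. The matrix $L$ is positive definite. Call $h\in\mathbb R^U$ \emph{$j$-harmonic} if $Lh$ vanishes outside $X_j$. For $y\in\mathbb R^{X_j}$, let $H_jy$ be the unique $j$-harmonic vector that equals $y$ on $X_j$. It is the extension of $y$ of least $L$-norm, and $S_j=H_j^\top LH_j$ is the Schur complement onto $X_j$. For a vector $h$ defined at least on $X_j$, let $\|h\|_{(j)}$ be the $S_j$-norm of its restriction to $X_j$. For $j\le k$ and $h\in\mathbb R^U$,
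\begin{equation}\label{eq:mono}
\|h\|_{(j)}\le\|h\|_{(k)}\le\|h\|_L,\qquad\text{with equality throughout if $h$ is $j$-harmonic.}
\end{equation}

Let $G_j$ be the inverse of the block of $L$ on $U\setminus X_{j-1}$, padded with zeros. So $G_0=L^{-1}$ and $G_{\Lambda+1}=0$. We use the standard identities
\begin{equation}\label{eq:green}
G_jLG_k=G_{\max\{j,k\}},\qquad G_k-G_{k+1}=H_kM_kH_k^\top.
\end{equation}
Here $M_k$ is the block of $G_k$ on $X_k$. Equivalently, it is the inverse of the block of $S_k$ on $X_k\setminus X_{k-1}$, padded with zeros. We also use $\|G_jy\|_L\le\|y\|_{L^{-1}}$ and $\|A^\top y\|_{L^{-1}}\le\|K^{-1/2}y\|_2$.

\paragraph{Target weights.} The matrix $\Pi_j=K^{1/2}A(G_0-G_{j+1})A^\top K^{1/2}$ is the orthogonal projection onto the space $\{K^{1/2}Ah: h\text{ is $j$-harmonic}\}$, which has dimension $|X_j|$. Let $\sigma^j$ be its diagonal. The \emph{target weight} of arc $i$ is
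\[
\tau_i=\frac1N+\sum_{j=0}^{\Lambda-1}\frac{\sigma^j_i}{n_j}.
\]
Thus $\sum_i\tau_i\le\Lambda+1$. In what follows, a dot denotes a derivative with respect to time.

\begin{lemma}\label{lem:weights}
(a) If $h$ is $j$-harmonic, then $\sqrt{\kappa_i}\,|a_i^\top h|\le R^j\sqrt{\tau_i}\,\|h\|_L$ for every arc $i$.

(b) If $\kappa$ changes differentiably, then $\|\dot\tau/\tau\|_\tau\le\|\dot\kappa/\kappa\|_\tau$.
\end{lemma}
\begin{proof}
(a) Since $\Pi_j$ fixes $K^{1/2}Ah$, the left side is at most $(\sigma_i^j)^{1/2}\|h\|_L$. We have $\sigma^j_i\le n_j\tau_i$. For $j=\Lambda$ this holds because $\sigma^\Lambda_i\le1\le n_\Lambda/N$.

(b) Let $\theta=\dot\kappa/\kappa$ and $\Theta=\diag(\theta)$. If $Q$ is the orthogonal projection onto the image of a fixed subspace under $K^{1/2}$, then $\dot Q=\frac12(\Theta Q+Q\Theta)-Q\Theta Q$. Hence $\dot Q_{ii}=\theta_iQ_{ii}-\sum_lQ_{il}^2\theta_l$. Now $\Pi_j=Q-Q'$, where $Q$ and $Q'$ are the projections of this kind given by $G_0$ and $G_{j+1}$. Subtracting the two formulas gives
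\[
\dot\sigma^j_i=\sum_l(\Pi_j)_{il}\,(I-Q-Q')_{il}\,\theta_l .
\]
The operator norm of $I-Q-Q'$ is at most $1$. So for any $y$, with $Y=\diag(y)$,
\[
y^\top\dot\sigma^j=\operatorname{tr}\big((Y\Pi_j)(\Pi_j\Theta)(I-Q-Q')\big)\le\|Y\Pi_j\|_F\|\Pi_j\Theta\|_F=\|y\|_{\sigma^j}\|\theta\|_{\sigma^j}.
\]
Divide by $n_j$, sum over $j$, and apply Cauchy--Schwarz to get $y^\top\dot\tau\le\|y\|_\tau\|\theta\|_\tau$. Take $y=\dot\tau/\tau$.
\end{proof}

\paragraph{The state.} The algorithm simulates a process in continuous time $t\in[0,t_{\rm end}]$. Its state consists of potentials $\phi\in\mathbb R^U$ and positive weights $w\in\mathbb R^N$. With $\mu=\mu_0e^{-t}$ and $\alpha=1/\log^2n$, the state determines
\[
s=c-A\phi,\qquad x=\frac{\mu w}s,\qquad \kappa=\Big(\frac w{s^2}\Big)^{1-\alpha},\qquad \rho=\frac{A^\top x-b}\mu,\qquad z=\ln\frac w\tau .
\]
From now on $L$, $G_j$, $H_j$, $S_j$ and $\tau$ refer to this $\kappa$. We want to keep both the \emph{imbalance} $\rho$ and the \emph{weight error} $z$ small while $\mu$ decreases. Appendix~\ref{sec:init} proves the following.

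\begin{lemma}\label{lem:start}
Given the sets $X_j$, in $O(D)$ rounds we can compute $\mu_0=n^{O(1)}$ and a state at time $0$ with $s>0$, $x\ge1/2$, $\rho=0$ and $\|z\|_\infty\le1/n$.
\end{lemma}

\subsection{Algorithm}\label{sec:algo}

Let $\Gamma=2^{\lceil\log^{2/3}n\rceil}=n^{o(1)}$. Note that $R$, $2^\Lambda$ and $\alpha^{-\Lambda}$ are all $\Gamma^{o(1)}$. Set
\[
\beta=\Gamma^{-3},\qquad \lambda_j=\Gamma^5R^j,\qquad \Delta_j=\Gamma^{-10}R^{-j}\qquad(0\le j\le\Lambda).
\]
Level $j$ reacts at rate $\lambda_j$, and is refreshed at the multiples of $\Delta_j$. We choose $t_{\rm end}=O(\log n)$ so that the final $\mu$ is a sufficiently small inverse polynomial.

\paragraph{The ideal motion.} Let $\psi_j(a)=\lambda_j\operatorname{sign}(a)\max\{|a|-j\beta,0\}$ and $\psi=\sum_{j=0}^\Lambda\psi_j$. Define
\[
f_j=\psi_j(z)\in\mathbb R^N,\qquad p_j=\lambda_jG_j\rho\in\mathbb R^U .
\]
Ideally we would move with $\dot w/w=-\sum_jf_j$ and $\dot\phi=-\sum_jp_j$. The faster terms $f_j$ act only on arcs with larger weight errors. The term $p_j$ vanishes on $X_{j-1}$, so the small separators feel only the slow terms.

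\paragraph{Lazy evaluation.} We approximate this motion using one operation. $\textsc{Update}_k(h,r)$ finds the vector $h'$ with $h'=h$ on $X_{k-1}$ and $Lh'=r$ outside $X_{k-1}$, namely
\[
h'=H_{k-1}(h|_{X_{k-1}})+G_kr .
\]
It then overwrites $h$ by $h'$ on $X_k\setminus X_{k-1}$ only. It does nothing if $X_k=X_{k-1}$.

We use this operation to maintain estimates $\hat p_j$ of $p_j$. We also use it to estimate $\tau$ by random projection, as in \cite{SS}. Let $\nu_k=\sum_{j=k}^{\Lambda-1}1/n_j\le2/n_k$. By \eqref{eq:green},
\begin{equation}\label{eq:tau}
\tau_i=\frac1N+\sum_{k=j_0}^J\nu_k\kappa_i\,\|M_k^{1/2}H_k^\top a_i\|_2^2 .
\end{equation}
Divide time into \emph{phases} of length $\Delta_J$. Each phase has its own $\Gamma^{15}$ random vectors in $\mathbb R^V$, called \emph{probes}. They are prepared in advance, level by level, and are not read before their phase starts. For the two arcs $i,i'$ of an edge, let $\pi_i=\kappa_{i'}/(\kappa_i+\kappa_{i'})$. If $Lh$ vanishes at the middle node of the edge $(u,v)$, then $|a_i^\top h|=\pi_i|h_u-h_v|$.

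\begin{algorithm}[H]
\caption{\textsc{Multi-Rate-Flow}}\label{alg}
\begin{algorithmic}[1]
\STATE Start from the state of Lemma~\ref{lem:start}, with all $\hat p_j=0$.
\FOR{$t=0,\Delta_\Lambda,2\Delta_\Lambda,\dots$ while $t<t_{\rm end}$}
  \FOR{$k=0,1,\dots,\Lambda$ such that $t$ is a multiple of $\Delta_k$ (a \emph{refresh} of level $k$)}
    \STATE For each $j\le k$, run $\textsc{Update}_k(\hat p_j,\lambda_j\rho)$.
    \STATE If $k=j_0$, compute $\widetilde S\approx_{\Gamma^{-7}}S_k$. Set each probe of a phase in $[t,t+\Delta_k)$ to $\sqrt{\nu_k}\,\widetilde S^{-1/2}\gamma$ on $X_k$, each with a fresh vector $\gamma$ of $4$-wise independent random signs.
    \STATE If $j_0<k\le J$, run $\textsc{Update}_k(g,\sqrt{\nu_k}A^\top K^{1/2}\gamma)$ for each probe $g$ of a phase in $[t,t+\Delta_k)$, each with a fresh vector $\gamma$ of independent random signs.
  \ENDFOR
  \STATE If a phase starts at $t$, split its probes into $\Theta(\log n)$ equal groups. For each edge $e=(u,v)$, let $Q_e$ be the median of the group averages of $(g_u-g_v)^2$.
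  \STATE For each arc $i$ of each edge $e$, let $\hat\tau_i=1/N+\kappa_i\pi_i^2Q_e$ and $\hat z_i=\ln(w_i/\hat\tau_i)$.
  \STATE During $[t,t+\Delta_\Lambda)$, move with the constant velocities $\dot w/w=-\psi(\hat z)$ and $\dot\phi=-\sum_j\hat p_j$.
\ENDFOR
\STATE Return $x'=x-\mu KAL^{-1}\rho$, rounded to the nearest integers.
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:correct}
Algorithm~\ref{alg} returns a minimum cost flow w.h.p.
\end{theorem}

We prove this assuming exact arithmetic, and discuss precision in Section~\ref{sec:impl}. Write $\omega=\dot w/w$ and $\delta=\dot s/s$, using right derivatives. The run is \emph{good up to time $t$} if the first three conditions below hold on $[0,t]$ and the fourth holds on $[0,t)$.
\begin{enumerate}
\item[(I1)] $\|z\|_\infty\le\Gamma^{-2}$.
\item[(I2)] $\sum_j(\|f_j\|_w+\|p_j\|_L)\le\Gamma$.
\item[(I3)] $s_i>0$ and $1/2\le\kappa_is_i^2/w_i\le2$ for all $i$.
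\item[(I4)] $\|\omega+\sum_jf_j\|_w\le1$ and $\|\dot\phi+\sum_jp_j\|_L\le1$.
\end{enumerate}
We will show that if the run is good up to $t$, then all four conditions hold strictly at $t$. \emph{Lemmas~\ref{lem:basic}--\ref{lem:trackw} assume that the run is good up to $t$.} Their bounds on derivatives refer to times before $t$.

\begin{lemma}\label{lem:basic}
The following hold up to time $t$.
\begin{enumerate}
\item[(a)] $\|\omega\|_w$, $\|\delta\|_w$, $\|\dot\kappa/\kappa\|_\tau$ and $\|\dot z\|_w$ are $O(\Gamma)$.
\item[(b)] $\sqrt{\kappa_i}\,|a_i^\top G_j\rho|\le\Gamma^{-4}\sqrt{\tau_i}$ and $\|\dot LG_j\rho\|_{L^{-1}}=O(\Gamma^{-3})$ for all $i$ and $j$.
\item[(c)] $\|\dot H_jy\|_L=O(\Gamma R^j)\|y\|_{(j)}$ for all $y$. Also $S_j(t')\approx_{O(\Gamma^{-9})}S_j(t'')$ whenever $|t'-t''|\le\Delta_j$.
\item[(d)] The vector $x'=x-\mu KAL^{-1}\rho$ is feasible, and $x/2\le x'\le2x$. All $w_i$ and $s_i$ lie between $n^{-O(1)}$ and $n^{O(1)}$.
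\end{enumerate}
\end{lemma}
\begin{proof}
(a) By (I3), $\|Ah/s\|_w^2$ is within a factor of $2$ of $\|h\|_L^2$ for every $h$. Since $\delta=-A\dot\phi/s$, the first two bounds follow from (I2) and (I4). The others follow from $\dot\kappa/\kappa=(1-\alpha)(\omega-2\delta)$, (I1) and Lemma~\ref{lem:weights}(b).

(b) Write $G_j\rho=\sum_{k\ge j}(G_k-G_{k+1})\rho$. By \eqref{eq:green}, the $k$-th term is $k$-harmonic, and its $L$-norm is at most $\|G_k\rho\|_L=\|p_k\|_L/\lambda_k$. Lemma~\ref{lem:weights}(a) and (I2) give the first bound. The second follows because, for any $h$,
\begin{equation}\label{eq:leak}
\|\dot Lh\|_{L^{-1}}\le\|(\dot\kappa/\kappa)\,K^{1/2}Ah\|_2\le O(\Gamma)\cdot\max_i\sqrt{\kappa_i/\tau_i}\,|a_i^\top h| .
\end{equation}

(c) Fix $y$ and let $h=H_jy$. Differentiating the equations that define $h$ gives $\dot h=-G_{j+1}\dot Lh$. Since $\dot h^\top Lh=0$, we also have $\frac{d}{dt}\|y\|_{(j)}^2=h^\top\dot Lh$. By \eqref{eq:leak} and Lemma~\ref{lem:weights}(a), $\|\dot Lh\|_{L^{-1}}=O(\Gamma R^j)\|y\|_{(j)}$. Both claims follow, as $\Gamma R^j\Delta_j=\Gamma^{-9}$.

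(d) We have $A^\top x'=A^\top x-\mu\rho=b$. By (b), (I1) and (I3), $|x'_i-x_i|/x_i=\kappa_i|a_i^\top G_0\rho|s_i/w_i\le2\Gamma^{-4}$. So $x'$ is feasible, and $x_i$ is at most twice the capacity of its edge. By (I1), $1/(2N)\le w_i\le2(\Lambda+1)$. Hence $s_i=\mu w_i/x_i\ge n^{-O(1)}$. Let $x^0,s^0$ be the initial values. Since $(x'-x^0)^\top(s-s^0)=0$, we get $s^\top x^0\le s^\top x'+(s^0)^\top x^0=O(\Lambda\mu_0)$. As $x^0\ge1/2$, this gives $s_i\le n^{O(1)}$.
\end{proof}

The next lemma is the core of the analysis. We bound the levels one at a time, from slow to fast. The levels already bounded act as an outside force, and the remaining levels together dissipate energy.

\begin{lemma}\label{lem:stable}
Conditions (I1), (I2) and (I3) hold strictly at time $t$.
\end{lemma}
\begin{proof}
Norms and inner products without a subscript are with respect to $w$. Let
\[
V_j=\frac{\|f_j\|^2}{2\lambda_j},\qquad E_j=\frac{\lambda_j}2\rho^\top G_j\rho=\frac{\|p_j\|_L^2}{2\lambda_j},\qquad d_j=\frac{Ap_j}s .
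\]
The function $\psi_j^2/(2\lambda_j)$ has derivative $\psi_j$, and $|f_j|/\lambda_j\le|z|\le\Gamma^{-2}$. Therefore
\begin{equation}\label{eq:V}
\dot V_j=\langle f_j,\dot z\rangle+\langle\omega,f_j^2/(2\lambda_j)\rangle\le\langle f_j,\omega-\dot\tau/\tau\rangle+O(\Gamma^{-1})\|f_j\| .
\end{equation}
Differentiating $\rho=A^\top(w/s)-b/\mu$ gives
\begin{equation}\label{eq:rho}
\dot\rho=A^\top\big((w/s)(\omega-\delta-\one)\big)+\rho .
\end{equation}
Using $\dot G_j=-G_j\dot LG_j$ and Lemma~\ref{lem:basic}(b),
\begin{equation}\label{eq:E}
\dot E_j=\langle d_j,\omega-\delta-\one\rangle+\frac{\|p_j\|_L^2}{\lambda_j}-\frac12p_j^\top\dot LG_j\rho\le\langle d_j,\omega-\delta-\one\rangle+O(\Gamma^{-3})\|p_j\|_L .
\end{equation}
Finally, Lemma~\ref{lem:weights}(b) and (I1) give
\begin{equation}\label{eq:contract}
\|\dot\tau/\tau\|\le e^{\Gamma^{-2}}(1-\alpha)\|\omega-2\delta\|\le(1-\alpha/2)\|\omega-2\delta\| .
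\end{equation}

Fix a level $k$. Let $B_k$ be the maximum over $[0,t]$ of $1+\|\one\|+\sum_{j<k}(\|f_j\|+\|p_j\|_L)$. Define
\[
F=\sum_{j\ge k}f_j,\qquad P=\sum_{j\ge k}d_j,\qquad \Phi=\sum_{j\ge k}(V_j+2E_j).
\]
By (I3) and (I4), $\|\omega+F\|$ and $\|\delta-P\|$ are $O(B_k)$. We sum \eqref{eq:V} and twice \eqref{eq:E} over $j\ge k$, and apply \eqref{eq:contract}. This gives
\[
\dot\Phi\le-\|F\|^2-2\langle P,F+P\rangle+(1-\alpha/2)\|F\|\,\|F+2P\|+O(B_k)(\|F\|+\|P\|)+O(1).
\]
The first two terms add up to exactly $-\frac12(\|F\|^2+\|F+2P\|^2)$. By the AM--GM inequality, the first three terms are therefore at most
\[
-\frac\alpha4\big(\|F\|^2+\|F+2P\|^2\big)\le-\frac\alpha6\big(\|F\|^2+\|P\|^2\big).
\]
Absorbing the linear term, we get $\dot\Phi\le-\frac\alpha{12}(\|F\|^2+\|P\|^2)+O(B_k^2/\alpha)$.

In each coordinate all $f_j$ have the same sign, so $\|F\|^2\ge\sum_{j\ge k}\|f_j\|^2$. By \eqref{eq:green}, $p_j^\top Lp_l\ge0$ for all $j$ and $l$, so $\|P\|^2\ge\frac12\sum_{j\ge k}\|p_j\|_L^2$. Together these give $\|F\|^2+\|P\|^2\ge\lambda_k\Phi/2$. Hence
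\[
\dot\Phi\le-\frac{\alpha\lambda_k}{24}\Phi+O(B_k^2/\alpha).
\]
At time $0$ we have $\lambda_k\Phi\le1$ by Lemma~\ref{lem:start}. So $\lambda_k\Phi=O(B_k^2/\alpha^2)$ on all of $[0,t]$. In particular $\|f_k\|+\|p_k\|_L=O(B_k/\alpha)$, which means that $B_{k+1}=O(B_k/\alpha)$ with an absolute constant. Since $B_0=O(\sqrt\Lambda)$, we obtain $B_{\Lambda+1}=\Gamma^{o(1)}$. So (I2) is strict.

For (I1), we have $|z_i|\le\Lambda\beta+|f_{\Lambda,i}|/\lambda_\Lambda\le\Lambda\Gamma^{-3}+\Gamma\sqrt{2N}/(\Gamma^5\sqrt N)<\Gamma^{-2}$. For (I3), Lemma~\ref{lem:basic}(d) gives $\kappa_is_i^2/w_i=(w_i/s_i^2)^{-\alpha}=1\pm o(1)$.
\end{proof}

It remains to show that the lazy estimates are accurate. Let $t_k\le t$ be the time of the last refresh of level $k$. Then $t_0\le t_1\le\dots\le t_\Lambda$, and no stored value on $X_k$ has changed since time $t_k$.

\begin{lemma}\label{lem:trackp}
At time $t$ we have $\|\dot\phi+\sum_jp_j\|_L=o(1)$.
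\end{lemma}
\begin{proof}
Fix $j$. By \eqref{eq:rho}, Lemma~\ref{lem:basic}(a) and $\|\rho\|_{L^{-1}}=\|p_0\|_L/\lambda_0$, we have $\|\dot\rho\|_{L^{-1}}=O(\Gamma)$. So Lemma~\ref{lem:basic}(b) gives $\|\dot p_j\|_L=O(\Gamma\lambda_j)$.

Let $\epsilon_k$ be the supremum of $\|\hat p_j-p_j\|_{(k)}$ over $[0,t]$. Both vectors vanish on $X_{j-1}$, so $\epsilon_{j-1}=0$. Consider a refresh of level $k\ge j$. The vector $h'$ found by $\textsc{Update}_k$ satisfies the same equations outside $X_{k-1}$ as $p_j$ does. So $h'-p_j$ is $(k-1)$-harmonic. By \eqref{eq:mono}, $\|\hat p_j-p_j\|_{(k)}\le\epsilon_{k-1}$ right after the refresh. Until the next refresh of level $k$, the vector $\hat p_j$ is constant on $X_k$, and the norm $\|\cdot\|_{(k)}$ changes by a factor less than $2$ by Lemma~\ref{lem:basic}(c). Hence
\[
\epsilon_k\le2\epsilon_{k-1}+O(\Gamma\lambda_j\Delta_k)\le2\epsilon_{k-1}+O(\Gamma^{-4}).
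\]
Thus $\|\hat p_j-p_j\|_L\le\epsilon_\Lambda=O(2^\Lambda\Gamma^{-4})$. Now sum over $j$.
\end{proof}

The weights need a bound on every single arc, so a bound in the $L$-norm is not enough. For $y\in\mathbb R^{X_j}$, define its \emph{lazy extension} $\widehat H_jy=y_\Lambda$ by
\[
y_j=y,\qquad y_k=\big(H_{k-1}(t_k)\,y_{k-1}\big)\big|_{X_k}\quad(j<k\le\Lambda).
\]
The point of the next lemma is that the error made at level $k$ shrinks like $R^{-k}$. This cancels the factor $R^k$ in Lemma~\ref{lem:weights}(a).

\begin{lemma}\label{lem:lazy}
At time $t$ we have $\sqrt{\kappa_i}\,|a_i^\top(\widehat H_j-H_j)y|=O(\Lambda\Gamma^{-9})\,R^j\sqrt{\tau_i}\,\|y\|_{(j)}$ for all $i$, $j$ and $y$.
\end{lemma}
\begin{proof}
Let $e_j=y$, and let $e_k=y_k-(H_{k-1}(t)y_{k-1})|_{X_k}$ for $k>j$. A $(k-1)$-harmonic vector is also $k$-harmonic. So by induction $H_k(t)y_k=\sum_{l=j}^kH_l(t)e_l$.

Fix $k>j$. For $t'\in[t_k,t]$ let $h(t')=\sum_{l=j}^{k-1}H_l(t')e_l$, and let $d=h(t)-h(t_k)$. We have $h(t)=H_{k-1}(t)y_{k-1}$, and $h(t_k)$ is $(k-1)$-harmonic at time $t_k$. Therefore
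\[
e_k=\big(H_{k-1}(t_k)(d|_{X_{k-1}})-d\big)\big|_{X_k}.
\]
By \eqref{eq:mono}, $\|e_k\|_{(k)}\le2\|d\|_{(k)}$ in the norm of time $t_k$. By Lemma~\ref{lem:basic}(c), each norm $\|\cdot\|_{(l)}$ with $l\le k$ varies by a factor less than $2$ on $[t_k,t]$. Integrating the bound on $\dot H_l$ from the same lemma, we get in the norms of time $t$
\[
R^k\|e_k\|_{(k)}\le O(\Gamma R^k\Delta_k)\sum_{l=j}^{k-1}R^l\|e_l\|_{(l)}=O(\Gamma^{-9})\sum_{l=j}^{k-1}R^l\|e_l\|_{(l)} .
\]
It follows that $\sum_{k>j}R^k\|e_k\|_{(k)}=O(\Lambda\Gamma^{-9})R^j\|y\|_{(j)}$. Finally, $(\widehat H_j-H_j)y=\sum_{k>j}H_k(t)e_k$, and we apply Lemma~\ref{lem:weights}(a) to each term.
\end{proof}

Consider a probe $g$ of the current phase. It is the restriction to $V$ of $\sum_{k=j_0}^J\widehat H_k\xi_k$, where $\xi_k\in\mathbb R^{X_k}$ is the random term added at time $t_k$. The signs used for this phase do not affect the state before the phase starts. So we may condition on that history, including the matrices $\widetilde S$. Then $g$ is a fixed linear function of its signs. The $\xi_k$ are independent with mean zero. Their covariance is $\nu_kM_k(t_k)$ for $k>j_0$, and $\nu_k\widetilde S^{-1}$ for $k=j_0$, where we note that $M_{j_0}=S_{j_0}^{-1}$.

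Call the phase \emph{accurate} if $Q_e=(1\pm\Gamma^{-7})\,\mathbb E(g_u-g_v)^2$ for every edge $e=(u,v)$. A linear form $Y$ in $4$-wise independent signs satisfies $\operatorname{Var}(Y^2)\le2(\mathbb EY^2)^2$. By the median-of-means argument \cite{AMS}, every phase is accurate w.h.p.

\begin{lemma}\label{lem:trackw}
If the current phase is accurate, then $\|\omega+\sum_jf_j\|_w=o(1)$ at time $t$.
\end{lemma}
\begin{proof}
First consider the time $t_\Lambda$ at which $\hat\tau$ was computed. By Lemma~\ref{lem:basic}(c), the covariance of $\xi_k$ is $\approx_{O(\Gamma^{-7})}\nu_kM_k(t_\Lambda)$. The lazy extensions $\widehat H_k$ with $k\le J$ are exactly harmonic at the middle nodes at this time. So accuracy gives
\[
\hat\tau_i=\frac1N+\big(1\pm O(\Gamma^{-7})\big)\sum_{k=j_0}^J\nu_k\kappa_i\,\|M_k^{1/2}\widehat H_k^\top a_i\|_2^2 .
\]
Every unit vector $y$ satisfies $\|M_k^{1/2}y\|_{(k)}\le1$. Lemma~\ref{lem:lazy} and $\nu_k\le2R^{-2k}$ therefore imply
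\[
\sqrt{\nu_k\kappa_i}\,\|M_k^{1/2}(\widehat H_k-H_k)^\top a_i\|_2=O(\Lambda\Gamma^{-9})\sqrt{\tau_i}.
\]
Comparing with \eqref{eq:tau}, we get $\hat\tau_i=(1\pm O(\Gamma^{-7}))\tau_i$. By Lemma~\ref{lem:basic}(a), $|\dot z_i|=O(\Gamma\sqrt N)$, so $z_i$ moves by $O(\Gamma^{-9})$ between $t_\Lambda$ and $t$. Hence $|\hat z_i-z_i|\le\Gamma^{-6}$ at time $t$.

Let $j\le\Lambda$ be the largest index with $j\beta<|z_i|+\Gamma^{-6}$. Between $z_i$ and $\hat z_i$, the slope of $\psi$ is at most $2\lambda_j$. If $j\ge1$, then $|\psi(z_i)|\ge\lambda_{j-1}\beta/2$. In either case,
\[
|\psi(\hat z_i)-\psi(z_i)|\le\Gamma^{-6}\big(2\lambda_0+4R\,|\psi(z_i)|/\beta\big).
\]
By (I2), the $w$-norm of the right side is $O(\sqrt\Lambda\,\Gamma^{-1}+R\Gamma^{-2})=o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:correct}]
The run is good up to time $0$ by Lemma~\ref{lem:start}. The state is continuous, so there is a largest $t\le t_{\rm end}$ up to which the run is good. W.h.p.\ all phases that have started by then are accurate. Suppose that $t<t_{\rm end}$. By Lemmas~\ref{lem:stable}, \ref{lem:trackp} and \ref{lem:trackw}, all four conditions are strict at $t$. The velocities are constant for a while after $t$, so the conditions continue to hold. This contradicts the choice of $t$.

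By Lemma~\ref{lem:basic}(d), the final $x'$ is feasible. Its cost exceeds the optimum by at most $s^\top x'=O(\Lambda\mu)$. Write $x'$ as a convex combination of vertices of the flow polytope. These are integral, and all but the unique optimum $x^*$ cost at least $1$ more than $x^*$. Their total coefficient is thus $O(\Lambda\mu)$. By the choice of $t_{\rm end}$, $\|x'-x^*\|_\infty\le1/4$.
\end{proof}

\subsection{Distributed Implementation}\label{sec:impl}

Each node of $V$ stores its own coordinates of $\phi$, of the $\hat p_j$ and of the probes. Each edge, with its middle node and its two arcs, is simulated by one of its endpoints in $V$. At the start of a phase, after the refreshes, neighbors exchange their coordinates of the $\hat p_j$ and of the probes of that phase.

\emph{The rest of the phase needs no communication.} The velocities on $V$ are constant during a phase, and the levels strictly between $J$ and $\Lambda$ do nothing. The update of level $\Lambda$, the estimate $\hat\tau$ and the motion of $w$ involve one edge at a time.

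For a refresh of level $k$ with $j_0\le k\le J$, we eliminate the middle nodes locally. This leaves the matrix $S_J$, which is a grounded Laplacian of $G$ by Lemma~\ref{lem:basic}(d). Each $\textsc{Update}_k$ is then one system in the principal submatrix of $S_J$ on $V\setminus X_{k-1}$. For $k>j_0$ we solve all systems of the refresh together by Theorem~\ref{thm:sep}, since $X_{k-1}\supseteq Z_{k-1}$.

For $k=j_0$ we use the first solver of Lemma~\ref{lem:solver} for the vectors $\hat p_j$, and Lemma~\ref{lem:schur} for $\widetilde S$. The $4$-wise independent signs of a probe come from a shared seed of $O(\log n)$ bits. So each node of $X_{j_0}$ computes its coordinates of all probes by itself. There are $\hO(\sqrt n)$ phases, and the whole run uses $\hO(\sqrt n)$ shared random bits. We broadcast them at the beginning.

\paragraph{Time analysis.} Computing the separators takes $\hO(n^{3/4}+\bar D)$ rounds. Level $k$ is refreshed $\hO(R^k)$ times. By the choice of $j_0$ and $J$,
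\[
\sqrt{n/\bar D}\le R^{j_0}=\hO\Big(\sqrt{n/\bar D}\Big),\qquad R^J=\hO(\sqrt n).
\]
A refresh of level $j_0$ takes $\hO(\sqrt n+D+n_{j_0})=\hO(\bar D)$ rounds. So this level takes $\hO(\sqrt{n\bar D})$ rounds in total. A refresh of level $k$ with $j_0<k\le J$ solves $q=\hO(R^{J-k})$ systems, with $\ell_{k-1}=\hO(n/R^{2k})$. In total this level takes
\[
\hO(R^k)\cdot\hO\big(n/R^{2k}+R^{J-k}n^{1/4}\big)=\hO\big(n/R^k+n^{3/4}\big)=\hO\big(\sqrt{n\bar D}\big)
\]
rounds. There are $O(\sqrt{\log n})$ levels, and computing $x'$ takes one more global solve. The running time is therefore $\hO(\sqrt{n\bar D})=\hO(n^{3/4}+\sqrt{nD})$.

\paragraph{Dealing with finite precision.} By Lemma~\ref{lem:basic}(d), all systems have polynomially bounded entries and condition numbers. So $O(\log n)$-bit numbers suffice to perform each update with additive error $n^{-C}$. By the maximum principle, a harmonic extension does not increase the $\ell_\infty$-norm, so these errors only add up over the levels. They do not build up over time, because every refresh overwrites the old values. For large $C$ they change the bounds of Lemmas~\ref{lem:trackp} and \ref{lem:trackw} by $o(1)$. The state is defined by the velocities actually used, so no other part of the proof is affected.

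\paragraph{Computing a maximum flow and a minimum cut.} Given terminals $s$ and $t$, set all costs and demands to zero. Add an edge $(\bot,s)$ of cost $-1$ and an edge $(t,\bot)$ of cost $0$, with capacities larger than the total capacity. A minimum cost flow of this instance is a maximum $s$-$t$ flow. The nodes reachable from $s$ in its residual graph form one side of a minimum $s$-$t$ cut. They can be found in $\tO(\sqrt nD^{1/4}+D)$ rounds \cite{GU}. This completes the proof of Theorem~\ref{thm:main}.

\appendix
\section*{Appendix}
\section{Preprocessing and the initial state}\label{sec:init}

We prepare the instance and prove Lemma~\ref{lem:start}. Apart from a constant number of global sums and maxima, all steps are local.

First we make the optimum unique by perturbing the costs, as in \cite{DS}. Let $W$ be the total capacity and let $W'=n^CW$. Replace $\cost(e)$ by $2WW'\cost(e)+r_e$, where $r_e$ is uniform in $\{1,\dots,W'\}$. An integral flow that is optimal for the new costs is optimal for the old ones. With the other perturbations fixed, the optimal value is a concave piecewise linear function of $r_e$ with integer slopes in $[0,\capa(e)]$. Two optimal flows can differ on $e$ only if $r_e$ is one of its at most $\capa(e)$ breakpoints. So the optimum is unique with probability at least $1-W/W'$.

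Next we add \emph{penalty edges}, whose cost is more than $n$ times the largest absolute cost. Each link gets one penalty edge of capacity $1$. Each node $v$ gets two penalty edges $(\bot,v)$ and $(v,\bot)$, called its \emph{anchors}, of a large capacity $W^*=n^{O(1)}$. Suppose that a feasible flow uses a penalty edge. Its difference from a feasible flow of the original instance contains a simple residual cycle that decreases some penalty edge and increases none. This cycle has negative cost. So the unique optimum is unchanged.

The initial flow fills every edge other than the anchors to half its capacity. The anchors of $v$ carry $(W^*+\iota_v)/2$ and $(W^*-\iota_v)/2$, where $\iota_v$ is chosen to meet the demand of $v$. It does not depend on $W^*$. This gives a feasible $x\ge1/2$. Let
\[
w_i^*=\frac1N+\frac14\sum_{j<\Lambda:\ v\in X_j}\frac1{n_j}
\]
for the four arcs of the anchors of $v$, and let $w^*_i=1/N$ for all other arcs. Set $\phi=0$ on $V$, and $\phi(m_e)=-2\mu_0w_i^*/\capa(e)$, where $i$ is either arc of $e$. Finally let $w=xs/\mu_0$. Then $\rho=0$.

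Below, $\epsilon$ denotes quantities that become smaller than any given inverse polynomial when first $W^*$ and then $\mu_0$ are chosen as large enough polynomials. Since $s_i=c_i+2\mu_0w_i^*/\capa(e)$, we have $s>0$ and $w=(1\pm\epsilon)w^*$. Now $\kappa_i=(x_i^2/(\mu_0^2w_i))^{1-\alpha}$. So the four anchor arcs of $v$ have a common conductance $\kappa_v$ up to a factor $1\pm\epsilon$, and every arc outside the anchors has conductance at most $\epsilon\min_v\kappa_v$.

Each anchor consists of two arcs in series, and the two anchors of $v$ are in parallel. Hence $S_J\approx_\epsilon\diag(\kappa_v)$. Let $j<\Lambda$. On $V$, the matrix $G_0$ equals $S_J^{-1}$, and $G_{j+1}$ is the padded inverse of the block of $S_J$ on $V\setminus X_j$. For an arc $i$ of an edge $(u,v)$,
\[
\sigma_i^j=\kappa_i\pi_i^2\,(\one_u-\one_v)^\top(G_0-G_{j+1})(\one_u-\one_v).
\]
This is $1/4\pm\epsilon$ for the anchor arcs of the nodes in $X_j$, and at most $\epsilon$ for all other arcs. Therefore $\tau=(1\pm\epsilon)w^*$, and $\|z\|_\infty\le1/n$ follows. \qed

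\end{document}
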